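\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[top=2.2cm,bottom=2.2cm,left=2.8cm,right=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sprod}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
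\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mean}{mean}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Quantum unique ergodicity along primes for symplectic linear maps of the multidimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the quantization of a single hyperbolic matrix $A\in\Sp_{2d}(\Z)$, $d\ge2$, all of whose powers have an irreducible characteristic polynomial. We prove that all its eigenvectors equidistribute when the semiclassical parameter runs over the primes that do not split completely in the field generated by $\lambda+\lambda^{-1}$, where $\lambda$ is an eigenvalue of $A$. No Hecke symmetry is imposed, no such prime is discarded, and nothing is assumed on the order of $A$ modulo the prime. On $\T^4$, this gives quantum unique ergodicity along all the primes of explicit arithmetic progressions. Split primes are also covered when two eigenvalues have comparable orders. The proof finds an action of rank two inside the cyclic group generated by $A$ modulo $p$, and rules out scars by means of the subspace theorem and Berend's rigidity theorem.
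\end{abstract}

\section{Introduction}

Must all the eigenvectors of a quantized chaotic system equidistribute in the semiclassical limit? Rudnick and Sarnak \cite{RS94} conjectured this property, called quantum unique ergodicity, for the Laplacian in negative curvature. The quantized linear maps of the torus of Hannay and Berry \cite{HB80} are the simplest model in which the question makes sense. Ferrari-Dominguez \cite{FD26} recently studied the elliptic and parabolic matrices, which have large families of semiclassical measures. For an ergodic matrix, most eigenvectors equidistribute \cite{BD96}. Exceptions were built by Faure, Nonnenmacher and De Bi\`evre \cite{FND03} on $\T^2$, and by Kelmer \cite{Kel10} in the presence of an invariant rational isotropic subspace. None is known for a matrix of size at least four whose powers are all irreducible.

The available proofs of quantum unique ergodicity for these maps pay one of two prices. Either the eigenvectors are required to respect additional symmetries, or the matrix is required to have a large order modulo the semiclassical parameter. The purpose of this article is to dispense with both, for all the primes that satisfy a splitting condition.

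\subsection{Quantized symplectic matrices and their semiclassical measures}

For each integer $N\ge1$ and each $\theta\in\T^{2d}$, one has a Hilbert space $\CH_N(\theta)$ of dimension $N^d$, on which an observable $a\in C^\infty(\T^{2d})$ acts by its Weyl quantization $\Op_N(a)$. For suitable values of $\theta$, a matrix $A\in\Sp_{2d}(\Z)$ is quantized by a unitary operator $M_N(A)$ on $\CH_N(\theta)$. We set
\[
\Delta_N(A,a)=\sup_{\theta,\psi}\left|\sprod{\Op_N(a)\psi}{\psi}-\int_{\T^{2d}}a\right|,
\]
where the supremum is over all these values of $\theta$ and all normed eigenvectors $\psi$ of $M_N(A)$. Quantum unique ergodicity holds along a set of integers if $\Delta_N(A,a)\to0$ along this set for every $a$. In other words, the Lebesgue measure is the only semiclassical measure arising from these values of $N$.

Throughout the paper we assume that $d\ge2$ and that
\begin{enumerate}
\item[(H1)] the characteristic polynomial of $A^j$ is irreducible over $\Q$ for every $j\ge1$,
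\item[(H2)] $A$ has at most two eigenvalues of modulus one.
\end{enumerate}
Assumption (H1) is generic, see \cite{Kim24} and its appendix. Assumption (H2) holds for every hyperbolic matrix. When $d=2$, it follows from (H1) and Kronecker's theorem.

\subsection{Primes that do not split}

The characteristic polynomial of $A$ can be written $X^d\chi^+(X+X^{-1})$ with $\chi^+\in\Z[X]$ irreducible of degree $d$. Let $\CN_A$ be the set of primes $p$ such that $\chi^+$ is not a product of linear factors over $\F_p$.

\begin{theorem}\label{thm_main}
Let $d\ge2$ and let $A\in\Sp_{2d}(\Z)$ satisfy \textup{(H1)} and \textup{(H2)}. Then, for every $a\in C^\infty(\T^{2d})$,
\[
\lim_{p\to+\infty,\ p\in\CN_A}\Delta_p(A,a)=0 .
\]
\end{theorem}

By Chebotarev's theorem, $\CN_A$ has density $1-1/|G|$ among the primes, where $G$ is the Galois group of $\chi^+$. This is at least $1-1/d$, and it equals $1-1/d!$ for a generic matrix. For $d=2$, quadratic reciprocity shows that $\CN_A$ consists, up to a finite set, of all the primes in certain arithmetic progressions. Here is an example.

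\begin{corollary}\label{cor_example}
Let
\[
A=\begin{pmatrix}0&I\\-I&S\end{pmatrix}\in\Sp_4(\Z)\qquad\text{with}\qquad S=\begin{pmatrix}5&1\\1&4\end{pmatrix}.
\]
Then all the eigenvectors of $M_p(A)$ equidistribute on $\T^4$ as $p\to+\infty$ through the primes congruent to $2$ or $3$ modulo $5$.
\end{corollary}

Let us compare Theorem \ref{thm_main} with earlier results. Kurlberg and Rudnick \cite{KR00} for $d=1$, and Kelmer \cite{Kel10} in higher dimension, proved the equidistribution of the joint eigenvectors of $M_N(A)$ and of the Hecke operators. Rivi\`ere and Wolf \cite{RW25} kept only one additional symmetry, a well-chosen integer matrix commuting with $A$, and obtained a Lebesgue component of weight at least $\frac12-\varepsilon$. For arbitrary eigenvectors and arbitrary $N$, semiclassical measures are known to have positive entropy \cite{Riv11} and, under (H1), full support \cite{DJ24,Kim24}.

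The equidistribution of all eigenvectors was proved for $d=1$ along special sequences of primes by Degli Esposti, Graffi and Isola \cite{DGI95}, and along a set of integers of density one by Kurlberg and Rudnick \cite{KR01}, see also Bourgain \cite{Bou07}. The closest result to ours is due to Kurlberg, Ostafe, Rudnick and Shparlinski \cite{KORS25}, who obtained a set of density one in higher dimension. Powers of a fixed prime were treated by Bhakta and Shparlinski \cite{BS25}. These works rely on the order of $A$ modulo $N$ being large. For primes, they need it to exceed a power of $p$, while the lower bounds known for every prime are only powers of $\log p$. They therefore leave out a set of primes which is sparse but not known to be finite. To our knowledge, Theorem \ref{thm_main} is the first result of this kind that holds at every large prime of a Chebotarev class.

\begin{remark}
The assumption $d\ge2$ is essential to the proof. The scarred eigenvectors of \cite{FND03} on $\T^2$ occur when $N$ runs over a binary linear recurrence. Deciding whether such a sequence has infinitely many prime terms is a problem of the same nature as that of Fibonacci primes.
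\end{remark}

\subsection{Split primes}

Theorem \ref{thm_main} is a special case of a criterion that also applies to split primes. Let $p$ be a prime that does not divide the discriminant of the characteristic polynomial of $A$. We denote by $\iota_A(p)$ the least $j\ge1$ for which $A$ has two eigenvalues $\lambda,\mu$ in $\overline{\F}_p$ such that
\[
\mu\ne\lambda^{\pm1}\qquad\text{and}\qquad \mu^j\text{ is a power of }\lambda .
\]

\begin{theorem}\label{thm_index}
Let $d\ge2$ and let $A\in\Sp_{2d}(\Z)$ satisfy \textup{(H1)} and \textup{(H2)}. Let $N_k=q_kp_k$, where the $p_k$ are primes tending to $+\infty$ and the sequences $(q_k)_k$ and $(\iota_A(p_k))_k$ are bounded. Then $\Delta_{N_k}(A,a)\to0$ for every $a\in C^\infty(\T^{2d})$.
\end{theorem}

The Frobenius automorphism shows that $\iota_A(p)=1$ for all large $p\in\CN_A$.

\begin{remark}
We do not prove quantum unique ergodicity along all integers, nor along all primes. General composite $N$ remain open, as do the sequences of split primes along which $\iota_A(p)\to+\infty$. The proof gives no rate of convergence, because the subspace theorem is ineffective.
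\end{remark}

\subsection{The method}

Suppose that a Fourier coefficient of frequency $n\ne0$ of an eigenvector does not tend to zero. The commutation relations then show that the sequence $\exp(2\pi i\,\sigma(A^tn,n)/N)$, $t\in\Z$, is a quotient of two positive definite sequences whose means are bounded below. We call a weak form of this property \emph{resonance}. The use of these commutation phases to constrain invariant states is in the spirit of the work of Narnhofer and Thirring \cite{NT95} on noncommutative tori.

Resonance survives linear combinations of shifts with bounded coefficients. This allows us to isolate a part of the sequence on which $A$ acts like an algebraic unit $\lambda$, while a power $A^g$, depending on $p$, acts like a fixed unit $\nu$ independent of $\lambda$. We obtain an action of $\Z^2$ on an auxiliary torus. It need not come from integer matrices commuting with $A$. Rigidity in higher rank was brought to quantum unique ergodicity by Lindenstrauss \cite{Lin06}, and it is used in \cite{AS13,RW25}. There the action is supplied by symmetries imposed on the eigenfunctions, whereas here it is present in every eigenvector.

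Berend's theorem \cite{Ber83} then shows that resonance forces each point of the orbit, after one of boundedly many shifts, to be close to a torsion point. The subspace theorem allows us to find a point of the orbit where this fails. This last step has its source in the work of Bugeaud, Corvaja and Zannier \cite{BCZ03} on greatest common divisors, which Corvaja, Rudnick and Zannier \cite{CRZ04} applied to the periods of matrices modulo $N$.

\medskip\noindent\textbf{Structure of the paper.} Section \ref{sec_quant} recalls what we need about the quantization. Resonant sequences are introduced in Section \ref{sec_res}. Section \ref{sec_arith} contains our application of the subspace theorem. In Section \ref{sec_rank2} we prove that a sequence carried by an action of rank two cannot be resonant. The results of the introduction are proved in Section \ref{sec_proof}.

\medskip\noindent\textbf{Notations, definitions and conventions.} We write $e(x)=e^{2\pi ix}$, and $\sigma$ is the standard symplectic form on $\R^{2d}$. If $E$ is a number field, the letter $\tau$ runs over all its embeddings in $\C$. An element $x$ of $E_\R=E\otimes\R$ has coordinates $x_\tau\in\C$, with $x_{\bar\tau}=\overline{x_\tau}$, and we set $|x|=\max_\tau|x_\tau|$. If $s$ takes values in $\F_p$, then $s/p$ is regarded as taking values in $\R/\Z$.

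\section{Quantization on the torus}\label{sec_quant}

We refer to \cite[sec. 2]{DJ24} or \cite[sec. 2]{FD26} for the construction. We use only the following facts. The space $\CH_N(\theta)$ carries unitary operators $T(n)$, $n\in\Z^{2d}$, the quantum translations by $n/N$. They satisfy $T(0)=I$, $T(-n)=T(n)^{-1}$ and
\begin{equation}\label{eq_comm}
T(n)T(n')=e\big(\sigma(n,n')/N\big)\,T(n')T(n).
\end{equation}
The Weyl quantization is given by
\begin{equation}\label{eq_weyl}
\Op_N(a)=\sum_{n\in\Z^{2d}}a_nT(n)\qquad\text{where}\qquad a(z)=\sum_{n\in\Z^{2d}}a_ne(\sigma(n,z)).
\end{equation}
Since $1$ is not an eigenvalue of $A$, for every $N$ there are values of $\theta$ for which $M_N(A)$ is defined. For each of them, the Egorov theorem reads
\begin{equation}\label{eq_egorov}
M_N(A)\,T(n)\,M_N(A)^{-1}=T(An).
\end{equation}

\section{Resonant sequences}\label{sec_res}

Let $\CW$ be the algebra of sequences $f:\Z\to\C$ that are finite sums
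\[
f(t)=\sum_{|z|=1}a_zz^t,\qquad\text{with}\qquad \norm f=\sum_z|a_z|\quad\text{and}\quad\mean(f)=a_1 .
\]
This norm is submultiplicative, dominates the supremum norm, and is invariant under translations and complex conjugation. The mean is the limit of the Ces\`aro averages.

Let $\eta>0$. We say that $\varphi:\Z\to\R/\Z$ is \emph{$\eta$-resonant} if there is a sequence $f\ge0$, called a \emph{weight}, such that $f$ and $fe(\varphi)$ belong to $\CW$ and
\[
\norm f\le1,\qquad\norm{fe(\varphi)}\le1,\qquad\mean(f)\ge\eta .
\]

\begin{proposition}\label{pro_quantum}
Let $\psi$ be a normed eigenvector of $M_N(A)$, let $n\in\Z^{2d}$ and suppose that $|\sprod{T(n)\psi}{\psi}|\ge\varepsilon>0$. Then $\varphi(t)=\sigma(A^tn,n)/N$ is $\varepsilon^4$-resonant.
\end{proposition}

\begin{proof}
Let $W$ be the multiple of $M_N(A)$ such that $W\psi=\psi$. By \eqref{eq_egorov}, we have $T(A^tn)=W^tT(n)W^{-t}$. Therefore
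\begin{align*}
G_1(t)&:=\sprod{T(-n)T(A^tn)\psi}{\psi}=\sprod{W^tT(n)\psi}{T(n)\psi},\\
G_2(t)&:=\sprod{T(A^tn)T(-n)\psi}{\psi}=\sprod{T(-n)\psi}{W^tT(-n)\psi}.
\end{align*}
Diagonalizing $W$, we see that $G_1$ and $G_2$ are elements of $\CW$ of norm one. The mean of $G_2$ is the squared norm of the projection of $T(-n)\psi$ on $\ker(W-I)$. This space contains $\psi$, so $\mean(G_2)\ge\varepsilon^2$. The relation \eqref{eq_comm} gives $G_1=e(\varphi)G_2$. Hence $f=|G_2|^2$ satisfies $fe(\varphi)=G_1\overline{G_2}$ and $\mean(f)\ge|\mean(G_2)|^2\ge\varepsilon^4$.
\end{proof}

A weight is large on a set of which boundedly many translates cover $\Z$. It is important that the next inequality holds for every $t$, and not only for most $t$.

\begin{lemma}\label{lem_cover}
Let $f\in\CW$ be nonnegative, with $\norm f\le1$ and $\mean(f)\ge\eta$. Set $m=\lceil16/\eta^2\rceil$. There are integers $t_1,\dots,t_m$ such that
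\[
\forall t\in\Z,\qquad\frac1m\sum_{r=1}^mf(t+t_r)\ge\frac\eta2 .
\]
\end{lemma}

\begin{proof}
Write $f(t)=\sum a_zz^t$ and choose the $t_r$ independently and uniformly in $\{1,\dots,T\}$. For $z\neq1$, the expectation of $|\frac1m\sum_rz^{t_r}|^2$ tends to $1/m$ as $T\to+\infty$. For $T$ large, there is thus a choice such that
\[
\sum_{z\ne1}|a_z|\,\Big|\frac1m\sum_rz^{t_r}\Big|\le\frac2{\sqrt m}\le\frac\eta2 .
\]
The left-hand side bounds $|\frac1m\sum_rf(t+t_r)-\mean(f)|$ for every $t$.
\end{proof}

\begin{lemma}[Filtering]\label{lem_filter}
Let $\eta>0$ and $D\ge1$. There exist $J\ge1$ and $\eta'>0$ with the following property. If $\varphi$ is $\eta$-resonant and $g\in\Z$, there is $j\in\{1,\dots,J\}$ such that, for every integer $H\ge1$ and all integers $F_0,\dots,F_D\in[-H,H]$, the sequence
\[
\varphi'(t)=\sum_{i=0}^DF_i\,\varphi(t+ijg)
\]
is $(\eta')^H$-resonant.
\end{lemma}

\begin{proof}
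Let $f$ be a weight for $\varphi$ and let $m,t_1,\dots,t_m$ be given by Lemma \ref{lem_cover}. By van der Waerden's theorem, there is $J=J(m,D)$ such that every coloring of $\{1,\dots,J\}$ with $m$ colors has a monochromatic progression of length $D+1$. Fix $t$ and color $u\in\{1,\dots,J\}$ with an index $r$ such that $f(t+ug+t_r)\ge\eta/2$. We obtain
\[
\sum_{r=1}^m\sum_{u,j=1}^Jf_j(t+ug+t_r)\ge(\eta/2)^{D+1}\qquad\text{where}\qquad f_j(t)=\prod_{i=0}^Df(t+ijg).
\]
Taking means in $t$, we find $j\le J$ such that $\mean(f_j)\ge\eta':=(\eta/2)^{D+1}/(mJ^2)$. By Jensen's inequality, $\mean(f_j^H)\ge(\eta')^H$. Finally, $f_j^H$ and $f_j^He(\varphi')$ are products of translates of $f$, of $fe(\varphi)$ and of $fe(-\varphi)$. They therefore have norm at most one.
\end{proof}

\section{An arithmetic interlude}\label{sec_arith}

We use the subspace theorem of Schmidt and Schlickewei in the following form, see \cite[cor. 7.2.5]{BG06}. The case $n=1$ is elementary, since the norm of a nonzero algebraic integer has modulus at least one.

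\begin{theorem}[Subspace theorem]\label{thm_subspace}
Let $E$ be a number field with ring of integers $\mathcal O_E$. For each $\tau$, let $\Lambda_{\tau,1},\dots,\Lambda_{\tau,n}$ be independent linear forms on $E^n$, with $\Lambda_{\bar\tau,i}=\Lambda_{\tau,i}$. Let $C,\varepsilon>0$, $L_k\to+\infty$ and $y^{(k)}\in\mathcal O_E^n$ be such that
\[
\max_i|y_i^{(k)}|\le e^{CL_k}\qquad\text{and}\qquad\prod_\tau\prod_{i=1}^n\big|\tau\big(\Lambda_{\tau,i}(y^{(k)})\big)\big|\le e^{-\varepsilon L_k}.
\]
Then some proper subspace of $E^n$ contains $y^{(k)}$ for infinitely many $k$.
\end{theorem}

The next lemma bounds the total quality of distinct lattice approximations to one point. The point is arbitrary, and the bound does not depend on the number of approximations. The canonical subspace used in the proof is an idea of Faltings and W\"ustholz \cite{FW94}. A related description of exceptional subspaces by vanishing subsums appears in the work of Evertse and Ferretti \cite{EF13}.

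\begin{lemma}\label{lem_approx}
Let $E$ be a number field of degree $D$, let $\fa\subset E$ be a finitely generated subgroup and let $M,K\ge1$. There exists $L_0$ with the following property. Suppose that $L\ge L_0$, that $x\in E_\R$, that $\alpha_1,\dots,\alpha_M\in\fa$ are pairwise distinct, and that
\[
|x_\tau-\tau(\alpha_a)|\le e^{Lw_{a,\tau}}\qquad\text{with}\qquad w_{a,\tau}=w_{a,\bar\tau}\in[-K,K].
\]
Then
\[
-\sum_{a=1}^M\sum_\tau w_{a,\tau}\le DK+1 .
\]
\end{lemma}

\begin{proof}
The case $M=1$ is trivial. Let $M\ge2$ and consider a sequence of counterexamples $x^{(k)}$, $\alpha^{(k)}\in\fa^M$, with $L_k\to+\infty$. We may suppose that the exponents converge, and we denote their limits by $w_{a,\tau}$. Thus $\sum_{a,\tau}w_{a,\tau}\le-DK-1$.

\emph{A degree on subspaces.} For a nonzero $c\in E^M$, set $w_\tau(c)=\max\{w_{a,\tau}\,|\,c_a\neq0\}$. Let $V_\tau^s$ be the subspace of vectors supported on $\{a\,|\,w_{a,\tau}\le s\}$. For a subspace $U\subset E^M$, define
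\[
\deg_\tau U=K\dim U-\int_{-K}^K\dim(U\cap V_\tau^s)\,ds\qquad\text{and}\qquad\deg U=\sum_\tau\deg_\tau U .
\]
Say that a basis of $U$ is $\tau$-adapted if it contains a basis of each $U\cap V^s_\tau$. Then $\deg_\tau U$ is the sum of the $w_\tau(c)$ over such a basis. In particular, the degree takes finitely many values. A $\tau$-adapted basis of a subspace of $U$ extends to a $\tau$-adapted basis of $U$. Since $(U+U')\cap V^s_\tau$ contains $(U\cap V^s_\tau)+(U'\cap V^s_\tau)$, we have
\begin{equation}\label{eq_submod}
\deg(U+U')+\deg(U\cap U')\le\deg U+\deg U' .
\end{equation}

Let $V=\{c\in E^M\,|\,\sum_ac_a=0\}$. A $\tau$-adapted basis of $V$ is formed by the differences between the coordinate vectors and one of smallest exponent. Hence
\[
\deg V=\sum_\tau\Big(\sum_aw_{a,\tau}-\min_aw_{a,\tau}\Big)\le-1 .
\]
Among the subspaces of $V$ of minimal degree, let $U$ have minimal dimension. Then $U\ne0$, and every proper subspace of $U$ has strictly larger degree. Moreover, $U$ is unique. Indeed, if $U'\subset V$ has the same degree and dimension, then \eqref{eq_submod} gives $\deg(U\cap U')\le\deg U$, so that $U\cap U'=U$.

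\emph{The subspace $U$ annihilates the approximations.} Write $c\cdot\alpha=\sum_ac_a\alpha_a$. For a fixed nonzero $c\in V$, the coordinates of $x^{(k)}$ cancel and we get
\begin{equation}\label{eq_small}
|\tau(c\cdot\alpha^{(k)})|=\Big|\sum_a\tau(c_a)\big(\tau(\alpha^{(k)}_a)-x^{(k)}_\tau\big)\Big|\le e^{L_k(w_\tau(c)+o(1))}.
\end{equation}
Pass to a subsequence for which $U_0=\{c\in U\,|\,\forall k,\ c\cdot\alpha^{(k)}=0\}$ has the largest possible dimension, and suppose that $U_0\ne U$. Choose $c^1,\dots,c^n\in U$ forming a basis of $U/U_0$, scaled so that $y^{(k)}=(c^i\cdot\alpha^{(k)})_i$ belongs to $\mathcal O_E^n$. By \eqref{eq_small}, the coordinates of $y^{(k)}$ are at most $e^{(K+1)L_k}$ for $k$ large.

For each $\tau$, extend a $\tau$-adapted basis of $U_0$ to a $\tau$-adapted basis of $U$ by vectors $c^{\tau,1},\dots,c^{\tau,n}$, making the same choice for $\tau$ and $\bar\tau$. There are independent linear forms $\Lambda_{\tau,i}$ such that $c^{\tau,i}\cdot\alpha^{(k)}=\Lambda_{\tau,i}(y^{(k)})$. By \eqref{eq_small},
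\[
\prod_\tau\prod_{i}\big|\tau\big(\Lambda_{\tau,i}(y^{(k)})\big)\big|\le e^{L_k(\deg U-\deg U_0+o(1))},
\]
and $\deg U-\deg U_0<0$. Theorem \ref{thm_subspace} provides $c\in U\setminus U_0$ with $c\cdot\alpha^{(k)}=0$ for infinitely many $k$. This contradicts the choice of the subsequence. Therefore $U_0=U$.

\emph{Conclusion.} Fix $\alpha=\alpha^{(k)}$ and $z\in\Z$ such that no $z+\alpha_a$ vanishes. The map $c\mapsto((z+\alpha_a)c_a)_a$ sends $U$ into $V$, because $c\cdot\alpha=0$ on $U$. It is invertible and preserves each $V_\tau^s$, so it preserves dimension and degree. By uniqueness, it maps $U$ to itself. Thus $U$ is stable under coordinatewise multiplication by $\alpha$, and every $c\in U$ satisfies
\[
\forall i\ge0,\qquad\sum_ac_a\alpha_a^i=0 .
\]
The $\alpha_a$ are distinct, so the Vandermonde determinant forces $c=0$. This contradicts $U\ne0$.
\end{proof}

\section{Actions of rank two}\label{sec_rank2}

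Let $\lambda,\nu$ be algebraic units and let $E=\Q(\lambda,\nu)$, of degree $D$. For $v=(i,j)\in\Z^2$, we set $h_v=\lambda^i\nu^j$. We say that the pair $(\lambda,\nu)$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $\lambda$ and $\nu$ are multiplicatively independent,
\item[(A2)] for every $\tau$, the numbers $|\tau(\lambda)|$ and $|\tau(\nu)|$ are not both equal to one,
\item[(A3)] there is $v\in\Z^2$ such that $\Q(h_v^j)=E$ for all $j\ge1$.
\end{enumerate}
We fix an admissible pair in this section. Our goal is the following statement.

\begin{proposition}\label{pro_nores}
Let $\eta>0$. For only finitely many primes $p$ do there exist an integer $g$ and a nonzero sequence $s:\Z\to\F_p$ such that $s/p$ is $\eta$-resonant and
\begin{equation}\label{eq_relations}
\forall t\in\Z,\qquad\sum_{i,j}F_{ij}\,s(t+i+jg)=0
\end{equation}
for every Laurent polynomial $F=\sum F_{ij}X^iY^j$ with integer coefficients that vanishes at $(\lambda,\nu)$.
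\end{proposition}

Let $R=\Z[\lambda^{\pm1},\nu^{\pm1}]$, which is an order of $E$. The group $\Z^2$ acts on the torus $\mathbb X=\Hom(R,\R/\Z)$ by $(h_v\xi)(r)=\xi(h_vr)$. The trace form identifies $\mathbb X$ with $E_\R/\fa$, where $\fa\subset E$ is the lattice dual to $R$, and the action becomes multiplication by $h_v$. For $\xi\in\mathbb X$, we let $\norm\xi$ be the minimum of $|x|$ over the lifts $x\in E_\R$ of $\xi$.

The maps $\kappa_\tau(v)=\log|\tau(h_v)|$ extend to linear forms on $\R^2$. Their sum is zero, because $\lambda$ and $\nu$ are units. None of them is zero, by (A2). They span the dual of $\R^2$, by (A1) and Dirichlet's unit theorem.

\subsection{Staying away from torsion points}

The set of $v$ for which $h_v\xi$ is close to zero is a union of convex polygons, one for each lattice approximation of $\xi$. Lemma \ref{lem_approx} bounds the sum of their perimeters. This shows that they cannot cover much of a square, unless one of them is large. All squares below are closed and have sides parallel to the axes.

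\begin{lemma}\label{lem_step}
Let $m\ge1$. There exist $c\in(0,1)$, an integer $\ell\ge2$ and $L_0\ge1$ with the following property. Let $\CB\subset\R^2$ be a square of side $L\ge L_0$ and let $\xi_1,\dots,\xi_m\in\mathbb X$ satisfy
\[
\forall r,\ \forall v\in\CB\cap\Z^2,\qquad\norm{h_v\xi_r}\ge e^{-cL}.
\]
Divide $\CB$ into $\ell^2$ squares of side $L/\ell$. Then one of them, $\CB'$, satisfies
\[
\forall r,\ \forall v\in\CB'\cap\Z^2,\qquad\norm{h_v\xi_r}\ge e^{-cL/(2\ell)}.
\]
\end{lemma}

\begin{proof}
The constants $C$ below depend only on $(\lambda,\nu)$. We choose $c$, then $\ell$, at the end of the proof, and $L_0$ is large in terms of them. After acting on the $\xi_r$ by some $h_v$, we may suppose that $\CB\subset[-L,L]^2$. Let $K$ exceed by one the maximum of the $|\kappa_\tau|$ on $[-1,1]^2$.

Suppose that the conclusion fails. Then, for one of the points $\xi=\xi_r$, at least $\ell^2/m$ of the small squares contain some $v\in\Z^2$ with $\norm{h_v\xi}<e^{-cL/(2\ell)}$. Let $x$ be a lift of $\xi$. For each of these squares, choose such a $v$, and choose $\alpha\in\fa$ with
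\begin{equation}\label{eq_close}
|h_v(x-\alpha)|<e^{-cL/(2\ell)}.
\end{equation}
Let $\alpha_1,\dots,\alpha_M$ be the distinct elements obtained, so that $M\le\ell^2$. Define
\[
w_{a,\tau}=\max\Big(-K,\ \frac1L\log|x_\tau-\tau(\alpha_a)|\Big),\qquad\rho_a=-\sum_\tau w_{a,\tau},
\]
and the convex sets
\[
\Pi_a=\{u\in L^{-1}\CB\ |\ \forall\tau,\ \kappa_\tau(u)+w_{a,\tau}\le0\}.
\]
If \eqref{eq_close} holds with $\alpha=\alpha_a$, then $\kappa_\tau(v/L)+w_{a,\tau}\le-c/(2\ell)$ for every $\tau$. It follows that $v/L\in\Pi_a$, that $|w_{a,\tau}|\le K$ and, on summing over $\tau$, that $\rho_a\ge c/(2\ell)$. If $L_0$ is large, Lemma \ref{lem_approx} applies for every $M\le\ell^2$ and gives
\begin{equation}\label{eq_sumrho}
\sum_a\rho_a\le DK+1,\qquad\text{hence}\qquad M\le C\ell/c .
\end{equation}

We now estimate the size of $\Pi_a$. For $u\in\Pi_a$, the numbers $-\kappa_\tau(u)-w_{a,\tau}$ are nonnegative and have sum $\rho_a$. Each $\kappa_\tau$ thus varies by at most $\rho_a$ on $\Pi_a$. As these forms span the dual of $\R^2$, the diameter and the perimeter of $\Pi_a$ are at most $C\rho_a$.

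Suppose next that $\Pi_a$ contains the disc of center $u$ and radius $\delta\ge1/L$. Let $v\in\Z^2$ be at distance at most one from $Lu$. Then $v\in\CB$ and
\[
\kappa_\tau(v)+Lw_{a,\tau}\le-(\delta L-1)\,\kappa_{\min},
\]
where $\kappa_{\min}>0$ is the least Euclidean norm of the forms $\kappa_\tau$. Hence $\norm{h_v\xi}\le e^{-(\delta L-1)\kappa_{\min}}$, and our hypothesis gives $\delta\le c/\kappa_{\min}+1/L$. For $L_0\ge1/c$, the inradius of $\Pi_a$ is therefore at most $Cc$. The area of a convex set is at most the product of its inradius and its perimeter, so the area of $\Pi_a$ is at most $Cc\rho_a$.

By Steiner's formula for the area of a neighborhood of a convex set, $\Pi_a$ meets at most $C(c\ell^2\rho_a+\ell\rho_a+1)$ of the rescaled squares of side $1/\ell$. Summing over $a$ and using \eqref{eq_sumrho}, we get
\[
\frac{\ell^2}m\le C_1\Big(c\ell^2+\frac\ell c\Big),
\]
where $C_1\ge1$ depends only on $(\lambda,\nu)$. This is false for $c=1/(4C_1m)$ and $\ell>4C_1m/c$.
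\end{proof}

The lemma can be iterated without loss in the constants.

\begin{lemma}\label{lem_avoid}
Let $m\ge1$. There is a sequence $(\varepsilon_J)_{J\ge1}$ of positive numbers with the following property. For every prime $p$ and all points $\xi_1,\dots,\xi_m\in\mathbb X$ of order $p$, there is $v\in\Z^2$ such that
\[
\forall r\le m,\ \forall J<p,\qquad\norm{J!\,h_v\xi_r}\ge\varepsilon_J .
\]
\end{lemma}

\begin{proof}
Let $c,\ell,L_0$ be given by Lemma \ref{lem_step}. A point of order $p$ has norm at least $c_0/p$, where $c_0$ is the least norm of a nonzero element of $\fa$. Set $L_J=\ell^{J-1}L_1$, with $L_1\ge L_0$ so large that
\[
\forall J\ge2,\qquad e^{-cL_{J-1}/2}\le\frac{\min(1,c_0)}J .
\]
We build squares $\CB_{p-1}\supset\dots\supset\CB_1$, with $\CB_J$ of side $L_J$, such that
\[
\forall r,\ \forall v\in\CB_J\cap\Z^2,\qquad\norm{J!\,h_v\xi_r}\ge e^{-cL_J}.
\]
Any square of side $L_{p-1}$ will do for $\CB_{p-1}$, since the points $(p-1)!\,h_v\xi_r$ have order $p$. Given $\CB_J$ with $J\ge2$, apply Lemma \ref{lem_step} to the points $J!\,\xi_r$. We obtain a square $\CB_{J-1}\subset\CB_J$ on which
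\[
\norm{(J-1)!\,h_v\xi_r}\ge\frac1J\norm{J!\,h_v\xi_r}\ge\frac1Je^{-cL_{J-1}/2}\ge e^{-cL_{J-1}}.
\]
It remains to take $\varepsilon_J=e^{-cL_J}$ and any $v\in\CB_1\cap\Z^2$.
\end{proof}

\subsection{Resonant points are torsion points}

Berend's theorem \cite[thm. 2.1]{Ber83} concerns a commutative semigroup of endomorphisms of a torus. Suppose that all the powers of some element have an irreducible characteristic polynomial, that each common eigenvector is strictly expanded by some element, and that two elements are multiplicatively independent. Then the only infinite closed invariant subset is the whole torus.

For our action, these three hypotheses are (A3), (A2) and (A1). A point with finite orbit is killed by some nonzero $h_v-1$, hence it is a torsion point. Therefore, \emph{every point of $\mathbb X$ of infinite order has a dense orbit}.

\begin{lemma}\label{lem_berend}
Let $\omega\in\mathbb X$ have infinite order. Let $\varsigma,\varsigma'$ be complex measures on $\T^2$ of total variation at most one, such that
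\[
\forall v\in\Z^2,\qquad\widehat\varsigma(v)\,e(\omega(h_v))=\widehat{\varsigma'}(v).
\]
Then $\varsigma(\{0\})=0$.
\end{lemma}

\begin{proof}
For an integer $L\ge1$, let $Q_L=\{0,\dots,L-1\}^2$ and
\[
S_\xi(y)=\sum_{u\in Q_L}e\big(\xi(h_u)+u\cdot y\big)\qquad\text{for}\quad\xi\in\mathbb X,\ y\in\T^2 .
\]
The integral of $|S_\xi(y)|^4$ over $\mathbb X\times\T^2$ counts the quadruples in $Q_L$ such that
\[
h_{u_1}h_{u_2}=h_{u_3}h_{u_4}\qquad\text{and}\qquad h_{u_1}+h_{u_2}=h_{u_3}+h_{u_4}.
\]
These equations force $\{u_1,u_2\}=\{u_3,u_4\}$, so the integral is at most $2L^4$. Since $S_\xi^2$ has at most $4L^2$ frequencies, we have $\norm{S_\xi}_\infty^4\le4L^2\int|S_\xi|^4$. The open set of $\xi$ such that $\norm{S_\xi}_\infty<2L^{3/2}$ is thus nonempty. It contains a point $h_v\omega$, with $v$ depending on $L$. For this $v$,
\[
\Big|\frac1{L^2}\sum_{u\in Q_L}\widehat\varsigma(v+u)\Big|=\frac1{L^2}\Big|\sum_{u\in Q_L}\widehat{\varsigma'}(v+u)\,e\big(-(h_v\omega)(h_u)\big)\Big|\le\frac{\norm{S_{h_v\omega}}_\infty}{L^2}\le\frac2{\sqrt L}.
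\]
By dominated convergence, the average on the left tends to $\varsigma(\{0\})$ as $L\to+\infty$, uniformly in $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_nores}]
Suppose that $s$ and $g$ exist for infinitely many primes $p$. We omit the dependence on $p$ and write $t(v)=i+jg$ for $v=(i,j)$. By \eqref{eq_relations}, for each $t\in\Z$ there is a point $\xi_t\in\mathbb X$ such that
\[
\forall v\in\Z^2,\qquad\xi_t(h_v)=s(t+t(v))/p .
\]
Since $s\ne0$, this point has order exactly $p$. Moreover, $h_v\xi_t=\xi_{t+t(v)}$.

Let $f$ be a weight for $s/p$ and let $t_1,\dots,t_m$ be given by Lemma \ref{lem_cover}. The number $m$ depends only on $\eta$. Apply Lemma \ref{lem_avoid} to $\xi_{t_1},\dots,\xi_{t_m}$ and set $t'_r=t_r+t(v)$, where $v$ is the vector it provides. Along a subsequence of primes, each $\xi_{t_r'}$ converges to a point $\omega_r$. We have $\norm{J!\,\omega_r}\ge\varepsilon_J$ for every $J$, so all the $\omega_r$ have infinite order.

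For $|z|=1$, the map $u\mapsto z^{t(u)}$ is a character of $\Z^2$. By the definition of a weight, the two functions
\[
u\mapsto f(t'_r+t(u))\qquad\text{and}\qquad u\mapsto f(t'_r+t(u))\,e\big(\xi_{t'_r}(h_u)\big)
\]
are thus Fourier transforms of measures on $\T^2$ of total variation at most one. After a further extraction, these measures converge weak-star to $\varsigma_r$ and $\varsigma'_r$. In the limit,
\[
\widehat{\varsigma_r}(u)\,e(\omega_r(h_u))=\widehat{\varsigma_r'}(u)\qquad\text{and}\qquad\frac1m\sum_{r=1}^m\widehat{\varsigma_r}(u)\ge\frac\eta2
\]
for every $u\in\Z^2$, the inequality coming from Lemma \ref{lem_cover}. Averaging it over large squares gives $\frac1m\sum_r\varsigma_r(\{0\})\ge\eta/2$. This contradicts Lemma \ref{lem_berend}.
\end{proof}

\section{Quantum unique ergodicity}\label{sec_proof}

Let $\mathcal E$ be the set of the $2d$ complex eigenvalues of $A$. They are conjugate algebraic units, and $\mathcal E$ is stable under inversion.

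\begin{lemma}\label{lem_eigen}
Let $b\ge1$.
\begin{enumerate}
\item There is $a\ge1$ such that, for $\lambda_1,\mu_1,\lambda_2,\mu_2\in\mathcal E$, the quotient $\lambda_1^a\mu_1^b/(\lambda_2^a\mu_2^b)$ is a root of unity only if $(\lambda_1,\mu_1)=(\lambda_2,\mu_2)$.
\item If $\lambda,\mu\in\mathcal E$ and $\mu\ne\lambda^{\pm1}$, then the pair $(\lambda,\mu^b)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
By (H1), no eigenvalue and no quotient of two distinct eigenvalues is a root of unity. If $\lambda_1=\lambda_2$, this gives the first claim for every $a$. If $\lambda_1\ne\lambda_2$, the quotient is a root of unity for at most one value of $a$. It suffices to avoid finitely many values.

The numbers $\lambda$ and $\mu$ have the same Weil height, which is positive by Kronecker's theorem. A relation $\lambda^i\mu^j=1$ thus forces $|i|=|j|$, and then $i=j=0$ since $\lambda/\mu^{\pm1}$ is not a root of unity. This proves (A1). For an embedding $\tau$ of $\Q(\lambda,\mu)$, the four eigenvalues $\tau(\lambda)^{\pm1},\tau(\mu)^{\pm1}$ are distinct, so (H2) implies (A2). Finally, by the first claim, the images of $(\lambda^a\mu^b)^j$ under the embeddings of $\Q(\lambda,\mu)$ are distinct for every $j\ge1$. Hence this number generates $\Q(\lambda,\mu)=\Q(\lambda,\mu^b)$, which proves (A3).
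\end{proof}

\subsection{Proof of Theorem \ref{thm_index}}

Suppose that the conclusion fails. Since the coefficients in \eqref{eq_weyl} are absolutely summable, there are $n\ne0$, $\varepsilon>0$ and, along a subsequence, normed eigenvectors $\psi_k$ such that $|\sprod{T(n)\psi_k}{\psi_k}|\ge\varepsilon$. We may suppose that $q_k=q$ is constant. By Proposition \ref{pro_quantum}, the sequence $\sigma(A^tn,n)/(qp)$ is $\varepsilon^4$-resonant for $p=p_k$. Raising its weight to the power $q$, we find that
\begin{equation}\label{eq_start}
t\mapsto\sigma(A^tn,n)/p\quad\text{is $\varepsilon^{4q}$-resonant.}
\end{equation}
We will deduce from this a sequence forbidden by Proposition \ref{pro_nores}.

\medskip\noindent\emph{Step 1: supports.} For each of our primes $p$, fix a prime ideal $\fp$ above $p$ in the field $\Q(\mathcal E)$, and denote reduction modulo $\fp$ by a bar. We discard finitely many primes so that the $\bar\lambda$, $\lambda\in\mathcal E$, are distinct. We consider sequences $s:\Z\to\F_p$ of the form
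\[
s(t)=\sum_{\lambda\in\mathcal E}c_\lambda\bar\lambda^t\qquad\text{with }c_\lambda\text{ in the residue field of }\fp .
\]
The coefficients are unique, and we call $\{\lambda\,|\,c_\lambda\ne0\}$ the \emph{support} of $s$.

The integer sequence $\sigma(A^tn,n)$ is not identically zero, because the vectors $A^tn$ span $\Q^{2d}$. Its coefficients on the sequences $\lambda^t$ are permuted transitively by the Galois group, so none of them vanishes. Hence its reduction has support $\mathcal E$ for all large $p$.

For $\lambda,\mu\in\mathcal E$, consider the least $j\ge1$ such that $\bar\mu^j$ is a power of $\bar\lambda$. We pass to an infinite set $\mathcal P$ of our primes along which each of these finitely many numbers is either constant or tends to $+\infty$. We write $\mu\preceq\lambda$ in the first case. We call $\lambda$ \emph{good} if $\mu\preceq\lambda$ for some $\mu\ne\lambda^{\pm1}$. Since $\iota_A(p)$ is bounded, there is a good eigenvalue $\lambda_0$.

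We say that $Z\subset\mathcal E$ \emph{occurs} if there is $\eta>0$ such that, for infinitely many $p\in\mathcal P$, some sequence $s$ with support $Z$ has $s/p$ $\eta$-resonant. By \eqref{eq_start}, $\mathcal E$ occurs. If $F=\sum F_iX^i\in\Z[X]$, the sequence $\sum_iF_i\,s(t+ig)$ has coefficients $c_\lambda F(\bar\lambda^g)$. Lemma \ref{lem_filter} therefore has the following consequence.

\begin{quote}
$(*)$ Suppose that $Z$ occurs along an infinite set of primes. Let $g$ be an integer depending on $p$, and let $(F^{(j)})_{j\ge1}$ be polynomials in $\Z[X]$ of bounded degree that do not depend on $p$. Then there are a fixed $j\ge1$ and an infinite subset of these primes along which the set
\[
\{\lambda\in Z\ |\ F^{(j)}(\bar\lambda^{jg})\ne0\}
\]
is constant and occurs.
\end{quote}

\noindent\emph{Step 2: keeping only good eigenvalues.} Let $\lambda\in\mathcal E$ be such that $\lambda_0\not\preceq\lambda$, and let $g$ be the order of $\bar\lambda$. The powers of $\bar\lambda$ are all the $g$-th roots of unity of the residue field. Hence, for any fixed $j$, we have $\bar\lambda_0^{jg}\ne1$ for large $p$. Applying $(*)$ with $F^{(j)}=X-1$ thus removes $\lambda$ from the support and keeps $\lambda_0$. We do so for each such $\lambda$ in turn.

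The remaining eigenvalues satisfy $\lambda_0\preceq\lambda$. They are good: this is the definition if $\lambda\ne\lambda_0^{\pm1}$, and otherwise $\bar\lambda$ and $\bar\lambda_0$ generate the same group. Thus some nonempty set of good eigenvalues occurs. Let $Z$ be such a set of minimal cardinality, and fix corresponding resonant sequences $s$. By minimality, whenever $(*)$ removes one element of $Z$, it removes all of them.

\medskip\noindent\emph{Step 3: the action of rank two.} Pick $\lambda\in Z$. As it is good, there are $\mu\ne\lambda^{\pm1}$ in $\mathcal E$, a fixed $b_0\ge1$ and an integer $g_0$ depending on $p$ such that $\bar\lambda^{g_0}=\bar\mu^{b_0}$. Apply $(*)$ with the integer $g_0$, taking for $F^{(j)}$ the characteristic polynomial of $A^{jb_0}$. This removes $\lambda$, hence all of $Z$. Set $g=jg_0$ and $b=jb_0$. Along a subsequence, each $\lambda'\in Z$ then satisfies
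\begin{equation}\label{eq_pairs}
\overline{\lambda'}^{\,g}=\overline{\mu'}^{\,b}
\end{equation}
for some $\mu'\in\mathcal E$ that does not depend on $p$. For $\lambda'=\lambda$ we take $\mu'=\mu$.

We claim that all the pairs $(\lambda',\mu')$ are Galois conjugate to $(\lambda,\mu)$. Let $a$ be given by Lemma \ref{lem_eigen}. Apply $(*)$ to $Z$ again, now with the integer $a+g$ and with
\[
F^{(j)}(X)=\prod_\tau\big(X-\tau(\lambda^a\mu^b)^j\big),
\]
where $\tau$ runs over the embeddings of $\Q(\lambda,\mu)$. By \eqref{eq_pairs}, $\overline{\lambda'}^{\,j(a+g)}$ is the reduction of $(\lambda'^a\mu'^b)^j$. Once more $\lambda$ is removed, hence so is all of $Z$. For a fixed $j$, the algebraic integer $F^{(j)}\big((\lambda'^a\mu'^b)^j\big)$ is thus divisible by infinitely many $\fp$, so it is zero. This means that $\lambda'^a\mu'^b/(\tau(\lambda)^a\tau(\mu)^b)$ is a root of unity for some $\tau$. By the choice of $a$, we get $(\lambda',\mu')=(\tau(\lambda),\tau(\mu))$, as claimed.

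Set $\nu=\mu^b$ and let $F=\sum F_{ij}X^iY^j$ be an integer Laurent polynomial that vanishes at $(\lambda,\nu)$. By the claim, it vanishes at every $(\lambda',\mu'^b)$. Using \eqref{eq_pairs}, we obtain
\[
\sum_{i,j}F_{ij}\,s(t+i+jg)=\sum_{\lambda'\in Z}c_{\lambda'}\,\overline{\lambda'}^{\,t}\,F\big(\overline{\lambda'},\overline{\mu'}^{\,b}\big)=0 .
\]
For infinitely many primes, we therefore have a nonzero sequence $s$ that satisfies \eqref{eq_relations} and such that $s/p$ is $\eta$-resonant, with $\eta$ fixed. The pair $(\lambda,\nu)$ is admissible by Lemma \ref{lem_eigen}. This contradicts Proposition \ref{pro_nores} and proves Theorem \ref{thm_index}. \qed

\subsection{Primes that do not split}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $p\in\CN_A$ be large. The polynomial $\chi^+$ has a root in $\overline{\F}_p\setminus\F_p$. This root is $\lambda+\lambda^{-1}$ for some eigenvalue $\lambda\in\overline{\F}_p$ of $A$. Then $\mu=\lambda^p$ is also an eigenvalue, and
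\[
\mu+\mu^{-1}=(\lambda+\lambda^{-1})^p\ne\lambda+\lambda^{-1}.
\]
Hence $\mu\ne\lambda^{\pm1}$ and $\iota_A(p)=1$. Theorem \ref{thm_index} applies with $q_k=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_example}]
The matrix $A$ is symplectic because $S$ is symmetric. Here $\chi^+=X^2-9X+19$, with roots $r_\pm=(9\pm\sqrt5)/2$. Both exceed $2$, so the eigenvalues of $A$ are positive, distinct and different from $1$. This gives (H2).

The norm $(r_+^2-4)(r_-^2-4)=205$ is not a rational square. Hence $r_+^2-4$ is not a square in $\Q(\sqrt5)$, and the four eigenvalues are conjugate. Their $j$-th powers are conjugate and distinct for every $j\ge1$, which gives (H1). Finally, $\chi^+$ has discriminant $5$, so it is irreducible modulo every prime $p\equiv2,3\pmod5$. Theorem \ref{thm_main} concludes.
\end{proof}

\end{document}
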